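# Near equality in the Bogomolov–Miyaoka–Yau inequality: hyperbolicity and Chern numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex projective manifold of dimension $n$ with ample canonical bundle, and let $\delta(X)$ be its defect in the Bogomolov–Miyaoka–Yau inequality. We prove the Green–Griffiths–Lang conjecture for $X$ whenever $\delta(X)\le (n+2)^{-7n}K_X^n$. With no smallness assumption, we prove that every Chern number of $X$ differs from the value given by Hirzebruch proportionality by at most $C_n\,\delta(X)$. Both results follow from a quantitative form of Simpson's flatness theorem for semistable Higgs bundles.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n\ge2$ with $K_X$ ample. Put

$$\delta(X)=c_2(X)\cdot K_X^{n-2}-\frac{n}{2(n+1)}K_X^n .$$

Yau [Y] proved that $\delta(X)\ge0$, with equality exactly when $X$ is a ball quotient. The equality case is now well understood. It was treated for singular minimal models of general type by Greb–Kebekus–Peternell–Taji [GKPT], in Kodaira dimension $n-1$ by Hao–Schreieder [HS], and for refined inequalities in intermediate numerical dimension by Müller [Mü1].

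Hao and Schreieder also settled Kollár's conjecture that $-c_1c_2$ of a minimal threefold is either zero or bounded away from zero. For the ratio $\delta(X)/K_X^n$ there is no such gap (Section 7). Nor should one expect near equality to give uniformization: there are simply connected surfaces of general type with $c_1^2/c_2$ arbitrarily close to $3$ [RU].

We show that two main consequences of uniformization, hyperbolicity and proportionality, nevertheless survive near equality in every dimension.

### Results

A sheaf is *generically generated* if its global sections generate it on a dense open set.

**Theorem A.** *Let $X$ be a smooth complex projective variety of dimension $n\ge 2$ with $K_X$ ample. For every rational number*

$$\alpha<\frac1{n+1}-(n+2)^6\left(\frac{\delta(X)}{K_X^n}\right)^{1/n},$$

*the bundle $\operatorname{Sym}^m\Omega_X\otimes\mathcal O(-m\alpha K_X)$ is generically generated for all sufficiently divisible $m$.*

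*In particular, if*

$$\delta(X)\le (n+2)^{-7n}K_X^n,$$

*then one can take $\alpha>0$. For such an $\alpha$ there is a proper Zariski closed subset $Z\subset X$ with the following properties.*

1. *Every nonconstant holomorphic map $\mathbb C\to X$ has image in $Z$.*
2. *$X$ is Kobayashi hyperbolic modulo $Z$.*
3. *Every positive-dimensional subvariety not contained in $Z$ is of general type. A curve $B\not\subset Z$ of geometric genus $g$ satisfies $\alpha\,K_X\cdot B\le 2g-2$.*
4. *A fixed smooth projective curve has only finitely many nonconstant maps to $X$ with image not contained in $Z$.*

Thus the Green–Griffiths–Lang conjecture, in its strong form, holds for these varieties.

**Theorem B.** *For each $n\ge2$ there is an effectively computable constant $C_n$ such that, for every smooth complex projective $n$-fold $X$ with $K_X$ ample and every partition $I$ of $n$,*

$$\left|\,c_I(X)-\frac{c_I(\mathbb P^n)}{c_1^n(\mathbb P^n)}\,c_1^n(X)\right|\le C_n\,\delta(X).$$

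*For $n=3$ one has $\left|\chi_{\rm top}(X)+\tfrac1{16}K_X^3\right|\le 2309\,\delta(X)$.*

The linear dependence on $\delta(X)$ is optimal, and the set $Z$ in Theorem A cannot be omitted (Section 7). There is also a counterpart in Kodaira dimension zero.

**Theorem C.** *If $X$ is a smooth complex projective $n$-fold with $K_X\equiv0$, $n\geq 2$, and $H$ is an ample line bundle, then $|c_I(X)|\le C_n'\,c_2(X)\cdot H^{n-2}$ for every partition $I$ of $n$. Here $C'_n$ depends only on $n$.*

### Previous results

For surfaces, Chern number criteria for hyperbolicity are classical. If $c_1^2>2c_2$, Miyaoka [Mi] showed that the cotangent bundle is almost everywhere ample, and Lu–Yau [LY] proved degeneracy of entire curves. Bogomolov [Bo] and McQuillan [McQ] treated the range $c_1^2>c_2$. So the new content of Theorem A is in dimension $n\ge3$.

In higher dimension, Demailly [De2] proved that entire curves in a variety of general type satisfy algebraic differential equations. Algebraic degeneracy is known under geometric hypotheses, for example for generic hypersurfaces of high degree [DMR], for compactifications of deep covers of locally symmetric varieties [Na], and for varieties with suitable big representations of the fundamental group [CDY]. Chern class inequalities have been used to control certain divisors not of general type [RT]. I know of no earlier condition on Chern numbers in dimension at least three, apart from $\delta=0$, that implies the conjecture.

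For higher Chern numbers, the best general bound I know is $|c_I(X)|\le C_nK_X^n$. It answers a question of Hunt and is due to Chang–Lopez [CL] for $n=3$ and Du–Sun [DS] in general. It does not improve as $\delta(X)/K_X^n\to0$. Müller [Mü2] characterizes ball quotients among smooth minimal models of general type by equalities of higher Chern numbers. For Calabi–Yau threefolds, see [KW] and [CB] for explicit bounds; Theorem C concerns all dimensions and all Chern numbers.

The constants here are far from optimal. The proofs of Theorems A and B use both the smoothness of $X$ and the ampleness of $K_X$, and I make no claim about singular minimal models.

### Method

We reduce the Higgs bundle $\Omega_X\oplus\mathcal O_X$ modulo a large prime $p$ and apply the inverse Cartier transform, as in Langer's proof of Bogomolov's inequality [La]. The resulting bundle is almost semistable. On a complete intersection surface, the first cohomology of all its twists is therefore bounded by the defect.

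The main point, Proposition 3.4, is that this bound propagates to all intermediate cohomology groups on $X$. Riemann–Roch then gives Theorem B. It also produces too many sections to fit in a subsheaf of smaller rank. A volume argument carries this generic generation back to characteristic zero.

The control of Frobenius pullbacks by resolutions follows Arapura [Ar]. Frobenius methods have also recently been applied to generalized Bogomolov–Gieseker inequalities [GBG].

## 2. A theorem on Higgs bundles

Let $X$ be a smooth complex projective variety of dimension $n\ge2$, and let $H$ be an ample line bundle. We use additive notation for line bundles and write $W(m)=W\otimes\mathcal O(mH)$.

A *graded Higgs bundle* is a vector bundle $E=E^0\oplus\dots\oplus E^w$, with $E^w\ne0$, together with a linear map $\theta:E\to E\otimes\Omega_X$ such that $\theta(E^i)\subset E^{i-1}\otimes\Omega_X$ and $\theta\wedge\theta=0$. It is *semistable* if no $\theta$-invariant subsheaf has larger $H$-slope than $E$. Ordinary vector bundles are the case $w=0$.

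Let $r=\operatorname{rk}E$ and $\eta=\frac1r\det E\in\operatorname{Pic}(X)_{\mathbb Q}$. Write the Chern roots of $E$ as $x_1+\eta,\dots,x_r+\eta$, so that $\sum x_i=0$. The discriminant of $E$, in the normalization we use, is

$$\gamma=-\tfrac12\Big(\sum x_i^2\Big)\cdot H^{n-2}=\Big(c_2(E)-\frac{r-1}{2r}c_1(E)^2\Big)\cdot H^{n-2}.$$

For rational $b>0$, call $E$ *$b$-bounded* if there are exact sequences

$$P_{n-1}\to\dots\to P_0\to E\to0,\qquad Q_{n-1}\to\dots\to Q_0\to E^*\to0,$$

in which all $P_i$ and $Q_i$ are direct sums of line bundles, and

- $M-\eta+bH$ is ample for each of the line bundles $M$ in the $P_i$;
- $M+\eta+bH$ is ample for each of the line bundles $M$ in the $Q_i$.

Every bundle is $b$-bounded for some $b$. In our applications $b$ will depend only on $n$.

**Theorem 2.1.** *Let $(E,\theta)$ be a semistable, $b$-bounded graded Higgs bundle.*

**(a)** *Let $P\in\mathbb Q[x_1,\dots,x_r]$ be symmetric and homogeneous of degree $j$, with $2\le j\le n$. Then*

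$$|P(x)\cdot H^{n-j}|\le C_P\,b^{j-2}\gamma ,$$

*where $C_P$ is effectively computable from $P$ alone. For $\mathrm{ch}_j(x)=\sum x_i^j/j!$ one has*

$$|\mathrm{ch}_j(x)\cdot H^{n-j}|\le\lfloor j/2\rfloor(2b)^{j-2}\gamma. \tag{1}$$

**(b)** *Let $t>0$ be rational, with*

$$t^nH^n>2n\cdot n!\,(2b)^{n-2}\gamma. \tag{2}$$

*Then $\operatorname{Sym}^mE^w\otimes\mathcal O(m(tH-\eta))$ is generically generated for all sufficiently divisible $m$.*

For $\gamma=0$, the vanishing in (a) is a known consequence of Simpson's theorem [Si, Theorem 2].

## 3. The cohomological estimate

### 3.1. Counting sections

This subsection works over any algebraically closed field. A *flag* is a chain

$$X=X_n\supset X_{n-1}\supset\dots\supset X_1=C$$

of smooth connected varieties, where $X_{j-1}$ is a divisor on $X_j$ of class $d_jH$. Put $e_j=d_{j+1}\cdots d_n$, so that $X_j$ has class $e_jH^{n-j}$ and $e_{j-1}=d_je_j$. Put $\kappa_j=1+d_2+\dots+d_j$ and $y_+=\max(y,0)$.

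The next lemma is a simple form of the Le Potier–Simpson estimate.

**Lemma 3.1.** *Let $W$ be a vector bundle on $X_j$ with $\mu_{\max}(W|_C)\le\beta\,(H\cdot C)$, where $\beta\in\mathbb R$. Every subsheaf $U\subset W$ of rank $\rho$ satisfies*

$$h^0(X_j,U)\le \rho\, e_jH^n\,\frac{(\beta+\kappa_j)_+^j}{j!}.$$

*Proof.* Let $j=1$ and $\mu=\mu_{\max}(W)$. If $\mu<0$, then $U$ has no sections. Otherwise it has none after twisting down by $\lfloor\mu\rfloor+1$ points. Hence $h^0(U)\le\rho(\mu+1)_+$, which suffices because $H\cdot C=e_1H^n\ge1$.

Let $j>1$. We may assume $U$ is saturated. Then $W/U$ is torsion free, so $U|_{X_{j-1}}$ is a subsheaf of $W|_{X_{j-1}}$ of rank $\rho$. Since $h^0(U(m))=0$ for $m\ll0$, the restriction sequences and induction give

$$h^0(U)\le\sum_{l\ge0}h^0\big(U(-ld_j)|_{X_{j-1}}\big)\le\frac{\rho\,e_{j-1}H^n}{(j-1)!}\sum_{l\ge0}(\beta+\kappa_{j-1}-ld_j)_+^{j-1}.$$

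By comparison with an integral, the last sum is at most $(\beta+\kappa_j)_+^j/(jd_j)$. ∎

### 3.2. Reduction modulo $p$

Let $(E,\theta)$ be as in Theorem 2.1. A semistable Higgs bundle stays semistable on a general hypersurface of suitable large degree [Si, Lemma 3.7]. So we can fix a flag for which $(E,\theta)|_C$ is a semistable Higgs bundle on $C$. Let $g$ be the genus of $C$.

Choose a finitely generated ring $R\subset\mathbb C$, smooth over $\mathbb Z$, over which all these data and the sequences $P_\bullet,Q_\bullet$ are defined. A *reduction* is the base change along a homomorphism $s:R\to\overline{\mathbb F}_p$. Reductions exist for all large $p$. After localizing $R$, we may assume that in every reduction:

- $p>\max(n,w+1)$, and the $X_j$ form a flag;
- the two sequences are exact;
- any prescribed finite set of ample classes remains ample;
- $(E,\theta)|_C$ is semistable.

The last condition is open. Indeed, the saturated subsheaves of slope larger than $\mu(E|_C)$ lie in finitely many proper Quot schemes, and invariance under $\theta$ is a closed condition there.

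Intersection numbers do not change under reduction. Since $R$ is smooth over $\mathbb Z$, every reduction lifts to the Witt vectors of length two. In particular, Kodaira vanishing holds on every $X_j$ in every reduction [DI, Corollaire 2.8].

For the rest of Section 3 we work on a reduction, keep the same notation, and write $F$ for the absolute Frobenius. **Constants implicit in $O(\cdot)$ may depend on the data over $R$, but not on the reduction.** They disappear when we divide by the leading power of $p$ and let $p\to\infty$.

The inverse Cartier transform of Ogus–Vologodsky [OV, Theorem 2.8] attaches to $(E,\theta)$ a vector bundle $V'$ with a connection $\nabla$. We need only the following property.

> $(*)$ There are horizontal subbundles $0=V'_{-1}\subset V'_0\subset\dots\subset V'_w=V'$ with $V'_i/V'_{i-1}=(F^*E^i,\nabla^{\rm can})$. The $p$-curvature of $\nabla$ induces $\pm F^*\theta$ on the associated graded bundle.

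This can be read off from the construction in [LSZ, §2.2]. There $V'$ is obtained by regluing $F^*E$ by the maps $\exp(h_{\alpha\beta}(F^*\theta))$. Locally $\nabla=\nabla^{\rm can}+\zeta_\alpha(F^*\theta)$, with $p$-curvature $\pm F^*\theta$. Here $h_{\alpha\beta}:F^*\Omega_X\to\mathcal O_X$ and $\zeta_\alpha:F^*\Omega_X\to\Omega_X$ are the Deligne–Illusie maps of local Frobenius liftings.

The following argument is standard; compare [La].

**Lemma 3.2.** $\mu_{\max}(V'|_C)-\mu_{\min}(V'|_C)\le(r-1)(2g-2)_+$.

*Proof.* Property $(*)$ is preserved by restriction to $C$. Let $U\subset V'|_C$ be a nonzero horizontal subbundle, with the induced filtration. By Cartier descent its graded pieces are $F^*G^i$ for subsheaves $G^i\subset E^i|_C$. The $p$-curvature preserves $U$, so $G=\bigoplus G^i$ is $\theta$-invariant. Therefore

$$\mu(U)=p\,\mu(G)\le p\,\mu(E|_C)=\mu(V'|_C).$$

It follows that no nonzero proper step $U$ of the Harder–Narasimhan filtration of the vector bundle $V'|_C$ is horizontal. For such a step, $\nabla$ induces a nonzero linear map $U\to(V'|_C/U)\otimes\Omega_C$. Hence consecutive Harder–Narasimhan slopes differ by at most $2g-2$. ∎

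Write $p=r\lfloor p/r\rfloor+u$ with $0\le u<r$, and define

$$V=V'\otimes(\det E)^{-\lfloor p/r\rfloor}.$$

The Chern roots of $V$ are $px_i+u\eta$. Fix $1\le k\le n$ and put $W=V^{\otimes k}$.

**Lemma 3.3.** *There is a constant $c$, independent of the reduction, such that for all $j$:*

1. *$\mu_{\max}(W|_C)\le c$ and $\mu_{\max}(W^*|_C)\le c$;*
2. *$H^q(X_j,W(m))=0$ for $q>0$ and $m\ge kbp+c$;*
3. *$H^q(X_j,W(m))=0$ for $q<j$ and $m\le-kbp-c$.*

*Proof.* (1) The slope of $V|_C$ is $u\,\eta\cdot C=O(1)$. By Lemma 3.2, all its Harder–Narasimhan slopes are $O(1)$. A bundle on $C$ with $\mu_{\min}>2g-1$ is globally generated. So $V(c_0)|_C$ and $V^*(c_0)|_C$ are globally generated for a fixed $c_0$. Their $k$-th tensor powers are then globally generated, and dualizing gives (1).

(2) Append the kernel of the map out of $P_{n-1}$ to obtain a finite locally free resolution of $E$. Its $k$-th tensor power is a finite locally free resolution of $E^{\otimes k}$, so it stays exact under $F^*$ and under restriction to $X_j$. Its terms in degrees $0,\dots,n-1$ are direct sums of line bundles $M_1+\dots+M_k$, with each $M_l$ occurring in some $P_i$.

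By $(*)$, the bundle $W$ has a filtration with associated graded bundle $F^*(E^{\otimes k})\otimes(\det E)^{-k\lfloor p/r\rfloor}$. Terms of the resolution in degree at least $n$ do not contribute to $H^q$ for $q>0$. So it suffices to show that the line bundles

$$p\sum_lM_l-k(p-u)\eta+mH=p\sum_l(M_l-\eta+bH)+ku\eta+(m-kbp)H$$

have no higher cohomology on $X_j$. Choose $c$ so that the finitely many classes $cH+ku\eta-K_{X_j}$ are ample on $X_j$. Kodaira vanishing then applies for $m\ge kbp+c$.

(3) Apply the same argument, with $Q_\bullet$, to $W^*(-m)\otimes K_{X_j}$, and use Serre duality. ∎

Lemmas 3.1 and 3.3(1), together with Serre duality, give for all $m$

$$h^0(X_j,W(m))\le r^ke_jH^n\frac{(m+O(1))_+^j}{j!},\qquad h^j(X_j,W(m))\le r^ke_jH^n\frac{(-m+O(1))_+^j}{j!}. \tag{3}$$

### 3.3. Intermediate cohomology

**Proposition 3.4.** *We have $\gamma\ge0$. For $2\le j\le n$ and $0<q<j$, uniformly in $m\in\mathbb Z$,*

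$$h^q(X_j,V^{\otimes k}(m))\le e_j\,(2kb)^{j-2}\,kr^{k-1}\gamma\,p^j+O(p^{j-1}).$$

*Proof.* By Lemma 3.3, these groups vanish unless $|m|<kbp+c$. Assume $m$ is in this range.

Let $j=2$. We have $\mathrm{ch}(W(m))=(\sum_i e^{px_i})^k\,e^{ku\eta+mH}$ and $\sum x_i=0$. So Riemann–Roch gives

$$\chi(X_2,W(m))=\tfrac12r^ke_2H^nm^2-e_2\,kr^{k-1}\gamma\,p^2+O(p).$$

By (3), $h^0+h^2\le\frac12r^ke_2H^nm^2+O(p)$. Subtracting, we get

$$h^1(X_2,W(m))\le e_2\,kr^{k-1}\gamma\,p^2+O(p).$$

Letting $p\to\infty$ shows that $\gamma\ge0$, so the bound holds for every $m$.

Let $j\ge3$. Let $B$ be the bound already obtained for the intermediate cohomology of all twists of $W$ on $X_{j-1}$. Consider the sequences

$$0\to W(m-d_j)|_{X_j}\to W(m)|_{X_j}\to W(m)|_{X_{j-1}}\to0.$$

For $1\le q\le j-2$, the group $H^q$ on $X_{j-1}$ is intermediate, so

$$h^q(X_j,W(m))\le h^q(X_j,W(m-d_j))+B.$$

For $q=j-1$, the group $H^{q-1}$ on $X_{j-1}$ is intermediate, so

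$$h^q(X_j,W(m))\le h^q(X_j,W(m+d_j))+B.$$

In either case, at most $2kbp/d_j+O(1)$ iterations reach a twist at which the group vanishes. Hence

$$h^q(X_j,W(m))\le\big(2kbp/d_j+O(1)\big)B.$$

Since $e_{j-1}/d_j=e_j$, this is the claimed bound. ∎

### 3.4. Proof of Theorem 2.1(a)

By Riemann–Roch,

$$\chi(X_j,V)=e_j\,p^j\,\mathrm{ch}_j(x)\cdot H^{n-j}+O(p^{j-1}).$$

By (3), $h^0(X_j,V)$ and $h^j(X_j,V)$ are $O(1)$. There are at most $\lfloor j/2\rfloor$ intermediate degrees of each parity. Apply Proposition 3.4 with $k=1$, divide by $e_jp^j$ and let $p\to\infty$. This proves (1).

Let $\sigma_i$ be the elementary symmetric polynomials. For positive integers $J=(i_1,\dots,i_l)$ with sum $k\le j$, let $T_J(x)$ be the part of degree $j$ of

$$\prod_{\nu=1}^l\sigma_{i_\nu}(e^{x_1},\dots,e^{x_r}).$$

The bundle $V_J=\bigotimes_\nu\bigwedge^{i_\nu}V$ satisfies

$$\chi(X_j,V_J)=e_j\,p^j\,T_J(x)\cdot H^{n-j}+O(p^{j-1}).$$

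Since $p>n$, it is a direct summand of $V^{\otimes k}$. So (3) and Proposition 3.4 give, in the same way,

$$|T_J(x)\cdot H^{n-j}|\le j\,(2kb)^{j-2}kr^{k-1}\gamma.$$

Finally, $P(x)$ is the part of degree $j$ of $P(e^{x_1}-1,\dots,e^{x_r}-1)$. This expression is a symmetric polynomial of degree at most $j$ in the $e^{x_i}$. Thus $P$ is a rational linear combination of the $T_J$, with coefficients depending only on $P$. This proves (a). ∎

### 3.5. Generic generation modulo $p$

**Proposition 3.5.** *Suppose $0<t\le2b$ satisfies (2). Then $V(\lceil tp\rceil)$ is generically generated in every reduction of sufficiently large characteristic.*

*Proof.* Put $m=\lceil tp\rceil$ and $\Gamma=(2b)^{n-2}\gamma$. By Riemann–Roch,

$$p^{-n}\chi(X,V(m))=\frac{r\,t^nH^n}{n!}+\sum_{j=2}^n\frac{t^{n-j}}{(n-j)!}\,\mathrm{ch}_j(x)\cdot H^{n-j}+O(1/p).$$

By (1), together with $t\le2b$ and $\sum_i1/i!<3$, the sum has absolute value at most $\frac{3n}2\Gamma$. By (3), $h^n(V(m))=0$ for large $p$. By Proposition 3.4, the intermediate groups of even degree have total dimension at most $\frac n2\Gamma p^n+O(p^{n-1})$. Therefore

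$$p^{-n}h^0(X,V(m))\ge\frac{r\,t^nH^n}{n!}-2n\Gamma+O(1/p).$$

Suppose the global sections generate a subsheaf of rank at most $r-1$. Lemma 3.1, applied to that subsheaf, gives

$$p^{-n}h^0(X,V(m))\le\frac{(r-1)\,t^nH^n}{n!}+O(1/p).$$

For large $p$ these two inequalities contradict (2). ∎

## 4. Return to characteristic zero

Sections in characteristic $p$ need not lift, so we compare volumes instead. Write $\mathbf B(D)$ for the stable base locus of a $\mathbb Q$-divisor $D$. We now denote reductions by a subscript $s$.

We use two known facts about a big $\mathbb Q$-divisor $L$ on a smooth complex projective variety $Y$ of dimension $N$.

**(F1)** There are birational morphisms $\nu:Y'\to Y$ from smooth projective varieties, and decompositions $\nu^*L\sim_{\mathbb Q} B+G$ with $B$ ample and $G$ effective, such that $B^N$ is arbitrarily close to $\operatorname{vol}(L)$ and $B^{N-1}\cdot G$ is arbitrarily small. This is Fujita approximation with the orthogonality estimate of [BDPP, Theorem 4.1].

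**(F2)** Suppose an irreducible subvariety $Z$ lies in $\mathbf B(L+A')$ for some ample $\mathbb Q$-divisor $A'$. Then there is $\sigma>0$ such that, for all sufficiently divisible $m$, every section of $mL$ vanishes to order at least $m\sigma$ along $Z$ [ELMNP, Proposition 2.8].

**Lemma 4.1.** *Let $D$ be a $\mathbb Q$-divisor on $Y$, let $A$ be very ample, and let $Z\subset Y$ be an irreducible subvariety, all defined over $R$. Suppose that for each rational $\varepsilon>0$ we have $Z_s\not\subset\mathbf B(D_s+\varepsilon A_s)$ in every reduction of sufficiently large characteristic. Then $Z\not\subset\mathbf B(D+\varepsilon A)$ for every rational $\varepsilon>0$.*

*Proof.* The hypothesis is preserved when $R$ is enlarged, and we do this freely.

*Step 1. If $L$ is a $\mathbb Q$-divisor and $v>\operatorname{vol}(L)$, then after enlarging $R$ we have $\operatorname{vol}(L_s)<v$ in every reduction.*

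By continuity of the volume, we may add a nonnegative multiple of $A$ and assume that $L$ is big. By (F1), choose $\nu$ and $B$ with

$$\frac{(\nu^*L\cdot B^{N-1})^N}{(B^N)^{N-1}}<v.$$

Polarize $Y'$ by a multiple of $B$, choose a flag, and define these data over $R$. Apply Lemma 3.1 to the line bundles $m\nu^*L_s$ and let $m\to\infty$. It shows that $\operatorname{vol}(L_s)$ is at most the left-hand side.

*Step 2.* Put $L=D+2\varepsilon A$. In large characteristic, $D_s+\varepsilon A_s$ is $\mathbb Q$-effective, so $\operatorname{vol}(L_s)\ge\varepsilon^N$. By Step 1, $L$ is big.

Suppose that $Z\subset\mathbf B(D+3\varepsilon A)$. Then $Z\ne Y$. Take a rational $\sigma\in(0,\varepsilon]$ as in (F2). Choose a birational morphism $\mu:Y''\to Y$ from a smooth projective variety which, over an open set $Y^\circ$, is the blowup of the smooth nonempty subvariety $Z\cap Y^\circ$. Let $G$ be the corresponding prime divisor on $Y''$.

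For sufficiently divisible $m$, semicontinuity gives

$$h^0\big(Y''_s,m(\mu^*L_s-\sigma G_s)\big)\ge h^0\big(Y'',m(\mu^*L-\sigma G)\big)=h^0(Y,mL).$$

The sections counted on the left are sections of $mL_s$ that vanish to order at least $m\sigma$ at every point of $Z_s\cap Y_s^\circ$.

In large characteristic, choose such a point $y$ outside $\mathbf B(D_s+\varepsilon A_s)$. For sufficiently divisible $m$, some section of $m(D_s+\varepsilon A_s)$ is nonzero at $y$. Multiplying it by the sections of $m\varepsilon A_s$ shows that $H^0(mL_s)$ surjects onto $\mathcal O_y/\mathfrak m_y^{m\sigma}$. Hence

$$h^0(Y_s,mL_s)\ge h^0(Y,mL)+\binom{m\sigma+N-1}{N}.$$

So $\operatorname{vol}(L_s)\ge\operatorname{vol}(L)+\sigma^N$ in every reduction of large characteristic. This contradicts Step 1. Since $\varepsilon$ was arbitrary, the lemma follows. ∎

*Proof of Theorem 2.1(b).* Let $Y=\mathbb P(E^w)$ be the bundle of one-dimensional quotients, with tautological class $\xi$. Omitting pullbacks from the notation, put

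$$D_t=\xi-\eta+tH.$$

Since $E^w$ is a quotient of $P_0$, the class $D_t$ is ample for $t\ge b$, and then the assertion is clear. So assume $t<b$. Choose a rational $t_0\in(0,t)$ that still satisfies (2), and a very ample divisor $A$ on $Y$.

In each reduction, $F^*E^w\otimes(\det E)^{-\lfloor p/r\rfloor}$ is a quotient of $V$. Moreover, $\mathcal O(p\xi)$ is a quotient of the pullback of $F^*E^w$ to $Y_s$. By Proposition 3.5, for large $p$ the line bundle

$$p\xi-(p-u)\eta+\lceil t_0p\rceil H=pD_{t_0}+\Theta_p,\qquad \Theta_p=u\eta+(\lceil t_0p\rceil-t_0p)H,$$

has no base points over a dense open subset of $X_s$.

The class $\Theta_p$ takes only finitely many values. So for fixed $\varepsilon>0$, the class $\varepsilon A-\Theta_p/p$ is ample in every reduction of large characteristic. In those reductions, $\mathbf B((D_{t_0}+\varepsilon A)_s)$ does not dominate $X_s$. By Lemma 4.1, no subvariety dominating $X$ lies in $\mathbf B(D_{t_0}+\varepsilon A)$.

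Write $D_t=\lambda D_{t_0}+(1-\lambda)D_b$ with $0<\lambda<1$. For small $\varepsilon>0$ this gives

$$D_t=\lambda(D_{t_0}+\varepsilon A)+A'$$

with $A'$ ample. Hence some linear system $|m_0D_t|$ has no base points on a general fibre $Y_x$ and embeds it. By Serre vanishing, the map

$$\operatorname{Sym}^lH^0(Y,m_0D_t)\to H^0(Y_x,lm_0\xi)$$

is surjective for $l\gg0$. Since

$$H^0(Y,mD_t)=H^0\big(X,\operatorname{Sym}^mE^w\otimes\mathcal O(m(tH-\eta))\big),$$

the bundle on the right is generated at $x$ for all sufficiently divisible $m$. ∎

## 5. A uniform bound for the cotangent bundle

From now on we work over $\mathbb C$. Put

$$a=\tfrac12(n^2+n+4),\qquad b_n=a\,n(n+1)(n+3)+1.$$

Then $b_3=577$, and $2b_n\le n(n+2)^4+2\le(n+2)^5$.

**Lemma 5.1.** *If $H=K_X$, then $\Omega_X\oplus\mathcal O_X$ is $b_n$-bounded. If $K_X\equiv0$, then $\Omega_X$ is $b_n$-bounded for every ample $H$.*

*Proof.* By Angehrn–Siu [AS], $K_X+L$ is globally generated if $L$ is ample and $L^{\dim S}\cdot S>\binom{n+1}2^{\dim S}$ for every positive-dimensional subvariety $S$. Hence $A=aH$ is globally generated in both cases.

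We use Castelnuovo–Mumford regularity with respect to $A$ [Laz, §1.8]. Kodaira vanishing gives

$$H^q(X,lA)=0\qquad(q>0,\ l\ge1). \tag{4}$$

So $\mathcal O_X$ is $(n+1)$-regular, and $B=(n+2)A$ is very ample [Laz, Example 1.8.22].

For $i=1$ and $i=n-1$, the rank $n$ bundle $G=\Omega_X^i\otimes\mathcal O((i+1)B)$ is globally generated, because $\Omega^i(i+1)$ is globally generated on projective space. Griffiths' vanishing theorem [Laz, §7.3] says that $K_X\otimes G\otimes\det G\otimes L$ has no higher cohomology when $L$ is ample. Since $\Omega_X^{n-1}=T_X\otimes K_X$, this applies to

$$\Omega_X\otimes\mathcal O\big(2K_X+2(n+1)B+L\big)\quad\text{and}\quad T_X\otimes\mathcal O\big((n+1)K_X+n(n+1)B+L\big).$$

The class $A-(n+1)K_X$ is ample. So $\Omega_X\otimes\mathcal O(lA)$ and $T_X\otimes\mathcal O(lA)$ have no higher cohomology for $l>n(n+1)(n+2)$. Thus $\Omega_X$ and $T_X$ are $(n+1)^3$-regular.

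If a bundle $G$ is $\ell$-regular, then the evaluation map

$$H^0(G\otimes\mathcal O(\ell A))\otimes\mathcal O(-\ell A)\to G$$

is surjective, and its kernel is $(\ell+n+1)$-regular. Indeed, the required vanishing of $H^1$ follows from (4) and the surjectivity of

$$H^0(G\otimes\mathcal O(\ell A))\otimes H^0(nA)\to H^0(G\otimes\mathcal O((\ell+n)A)).$$

The required vanishing of $H^q$ for $2\le q\le n$ follows from (4) and the regularity of $G$.

Iterating, we resolve $\Omega_X$ and $T_X$ through degree $n-1$ by direct sums of bundles $\mathcal O(-lA)$ with

$$l\le(n+1)^3+(n-1)(n+1)=n(n+1)(n+3).$$

In the first case of the lemma, add a summand $\mathcal O_X$ in degree zero. Since $\eta=H/(n+1)$ in the first case and $\eta\equiv0$ in the second, the required classes are ample. ∎

## 6. Proofs of the main theorems

If $K_X$ is ample and $H=K_X$, or if $K_X\equiv0$ and $H$ is ample, then $X$ has a Kähler–Einstein metric in the class $c_1(H)$, by Aubin and Yau. Hence $\Omega_X$ is $H$-semistable, by the Kobayashi–Lübke theorem.

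*Proof of Theorem C.* Apply Theorem 2.1(a) with $j=n$ to $E=\Omega_X$ and $\theta=0$. Here $b=b_n$, $\eta\equiv0$ and $\gamma=c_2(X)\cdot H^{n-2}$. ∎

Now let $H=K_X$ be ample. Following Simpson, take

$$E^1=\Omega_X,\qquad E^0=\mathcal O_X,\qquad\theta=\mathrm{id}:E^1\to E^0\otimes\Omega_X.$$

A nonzero invariant subsheaf meets $E^0$ nontrivially. If its image in $\Omega_X$ has rank $k$, then its slope is at most

$$\frac k{k+1}\cdot\frac{K_X^n}n\le\frac{K_X^n}{n+1}=\mu(E).$$

So $E$ is semistable, and Theorem 2.1 applies with

$$r=n+1,\qquad\eta=\frac{K_X}{n+1},\qquad\gamma=\delta(X),\qquad b=b_n.$$

*Proof of Theorem B.* We have $c_i(\Omega_X)=\sigma_i(x_1+\eta,\dots,x_{n+1}+\eta)$. Expand $c_I(\Omega_X)$ in powers of $\eta$. The term of degree zero in $x$ is

$$\prod_{i\in I}\binom{n+1}i\,\eta^n=\frac{c_I(\mathbb P^n)}{c_1^n(\mathbb P^n)}K_X^n.$$

The term of degree one vanishes because $\sum x_i=0$. The remaining terms have the form $P_j(x)\cdot K_X^{n-j}$, where $2\le j\le n$ and $P_j$ depends only on $I$ and $j$. Theorem 2.1(a) bounds each of them by a constant times $\delta(X)$. Multiplying by $(-1)^n$ gives the first statement.

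For $n=3$, the expansion reads

$$-\chi_{\rm top}(X)=\tfrac1{16}K_X^3+\tfrac12\delta(X)+2\,\mathrm{ch}_3(x).$$

By (1), $|\mathrm{ch}_3(x)|\le1154\,\delta(X)$, which gives the stated constant. ∎

*Proof of Theorem A.* Put $t=\frac1{n+1}-\alpha$. Then $t>0$ and $t^nK_X^n>(n+2)^{6n}\delta(X)$. Moreover,

$$2n\cdot n!\,(2b_n)^{n-2}\le(n+2)^{n+2}(n+2)^{5(n-2)}\le(n+2)^{6n}.$$

So (2) holds. Since $tH-\eta=-\alpha K_X$, Theorem 2.1(b) gives the first assertion. If $\delta(X)\le(n+2)^{-7n}K_X^n$, then every rational $\alpha<\frac1{n+1}-\frac1{n+2}$ is allowed.

The remaining deductions are classical. Fix an allowed $\alpha>0$ and a sufficiently divisible $m$, and put $L=\mathcal O(m\alpha K_X)$. Let $s_1,\dots,s_N$ be a basis of $H^0(\operatorname{Sym}^m\Omega_X\otimes L^{-1})$. Let $Z$ be the proper closed set where they fail to generate.

(1) and (2). Give $L$ a metric with positive curvature form $\omega$. For $v\in T_X$, set

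$$\Phi(v)=\Big(\sum_i|s_i(v)|^2\Big)^{1/m}.$$

This function is continuous and satisfies $\Phi(zv)=|z|^2\Phi(v)$. It is positive on nonzero vectors over $X\setminus Z$. By compactness it is bounded by a multiple of $|v|_\omega^2$.

Let $f$ be a holomorphic map from the unit disc to $X$, and put $\lambda=\Phi(f')$. The $s_i(f')$ are holomorphic sections of $f^*L^{-1}$. So either $\lambda\equiv0$, or

$$i\partial\bar\partial\log\lambda\ge\tfrac1mf^*\omega\ge c\,\lambda\; i\,dz\wedge d\bar z$$

in the sense of currents, with $c>0$ independent of $f$. The Ahlfors–Schwarz lemma [De1, §3] gives $\lambda(z)\le c'(1-|z|^2)^{-2}$, with $c'$ independent of $f$.

Thus the Kobayashi pseudodistance dominates a positive multiple of the pseudodistance defined by $\Phi^{1/2}$. It therefore separates any two distinct points that are not both in $Z$. This is (2). Statement (1) follows, because the Kobayashi pseudodistance vanishes along an entire curve.

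(3) Let $f:S\to X$ be a resolution of a $k$-dimensional subvariety not contained in $Z$, with $k\geq 1$. The map $f^*\Omega_X\to\Omega_S$ is generically surjective, so $\operatorname{Sym}^m\Omega_S\otimes f^*L^{-1}$ is generically generated. Its determinant therefore has a nonzero section. This says that $K_S-k\alpha f^*K_X$ is $\mathbb Q$-effective, so $K_S$ is big. For $k=1$, taking degrees gives the stated inequality.

(4) Let $f:B\to X$ be such a map. The argument for (3) gives $\alpha\deg f^*K_X\le2g(B)-2$. So these maps lie in a part of $\operatorname{Hom}(B,X)$ of finite type. If $v\in H^0(B,f^*T_X)$, then $s_i(v)\in H^0(B,f^*L^{-1})=0$ for all $i$, which forces $v=0$. Each such map is therefore an isolated point of $\operatorname{Hom}(B,X)$, and there are only finitely many. ∎

## 7. Examples and sharpness

The following standard examples show, in every dimension $n\ge2$, that:

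- the range of Theorem A contains varieties that are not ball quotients;
- the set $Z$ can be forced to contain a divisor;
- the error term in Theorem B has the optimal order.

Their hyperbolicity was known from their locally symmetric structure [Na].

Let $X_0$ be the smooth toroidal compactification of a noncompact ball quotient by a neat arithmetic lattice. Its boundary is a disjoint union of abelian varieties $D_i$ with negative normal bundles. The class $L_0=K_{X_0}+\sum D_i$ is pulled back from an ample class on the Baily–Borel compactification, which contracts exactly the $D_i$.

Given $N$, residual finiteness provides a normal subgroup of finite index for which the induced map of toroidal compactifications $\pi:X\to X_0$ has ramification index $N_i\ge N$ over each $D_i$. Let $D$ be the boundary of $X$. Then

$$D=\pi^*\sum D_i/N_i,\qquad K_X=\pi^*L_0-D,$$

so $K_X$ is ample for large $N$. Put $v=D\cdot(-D)^{n-1}>0$. Then

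$$K_X^n=(\pi^*L_0)^n-v,\qquad v/K_X^n=O(N^{-n}).$$

The residue sequence gives $c(\Omega_X)=c(\Omega_X(\log D))(1-D)$. The bundle $\Omega_X(\log D)|_D$ is an extension of trivial bundles, so its Chern classes vanish. Hence every Chern number of $\Omega_X$ other than $K_X^n$ equals the corresponding Chern number of $\Omega_X(\log D)$. The latter satisfy Hirzebruch proportionality [Mum].

It follows that $\delta(X)=\frac n{2(n+1)}v$, and that for $I\ne(1,\dots,1)$,

$$\left|c_I(X)-\frac{c_I(\mathbb P^n)}{c_1^n(\mathbb P^n)}c_1^n(X)\right|=\frac{2(n+1)}n\cdot\frac{c_I(\mathbb P^n)}{c_1^n(\mathbb P^n)}\,\delta(X).$$

Thus $\delta(X)/K_X^n$ is positive and tends to zero as $N\to\infty$, while the deviation in Theorem B is a fixed positive multiple of $\delta(X)$. Each $X$ contains abelian divisors, and these must lie in $Z$.

## References

[Ar] D. Arapura, *Frobenius amplitude and strong vanishing theorems for vector bundles*, Duke Math. J. 121 (2004).

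[AS] U. Angehrn, Y.-T. Siu, *Effective freeness and point separation for adjoint bundles*, Invent. Math. 122 (1995).

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

[Bo] F. Bogomolov, *Families of curves on a surface of general type*, Dokl. Akad. Nauk SSSR 236 (1977).

[CB] *Chern bounds and tangent geometry of polarized Calabi–Yau threefolds*, arXiv:2609.17513.

[CDY] B. Cadorel, Y. Deng, K. Yamanoi, *Hyperbolicity and fundamental groups of complex quasi-projective varieties*, arXiv:2212.12225.

[CL] M.-C. Chang, A. F. Lopez, *A linear bound on the Euler number of threefolds of Calabi–Yau and of general type*, Manuscripta Math. 105 (2001).

[De1] J.-P. Demailly, *Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

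[De2] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, arXiv:1011.3636.

[DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).

[DMR] S. Diverio, J. Merker, E. Rousseau, *Effective algebraic degeneracy*, Invent. Math. 180 (2010).

[DS] R. Du, H. Sun, *Inequalities of Chern classes on nonsingular projective $n$-folds of Fano and general type with ample canonical bundle*, arXiv:1712.03458.

[ELMNP] L. Ein, R. Lazarsfeld, M. Mustaţă, M. Nakamaye, M. Popa, *Asymptotic invariants of base loci*, Ann. Inst. Fourier 56 (2006).

[GBG] *Generalized Bogomolov–Gieseker inequalities via Frobenius*, arXiv:2610.18595.

[GKPT] D. Greb, S. Kebekus, T. Peternell, B. Taji, *The Miyaoka–Yau inequality and uniformisation of canonical models*, arXiv:1511.08822.

[HS] F. Hao, S. Schreieder, *Equality in the Bogomolov–Miyaoka–Yau inequality in the non-general type case*, arXiv:2003.14020.

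[KW] A. Kanazawa, P. M. H. Wilson, *Trilinear forms and Chern classes of Calabi–Yau threefolds*, arXiv:1201.3266.

[La] A. Langer, *Bogomolov's inequality for Higgs sheaves in positive characteristic*, Invent. Math. 199 (2015).

[Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.

[LSZ] G. Lan, M. Sheng, K. Zuo, *Nonabelian Hodge theory in positive characteristic via exponential twisting*, Math. Res. Lett. 22 (2015), arXiv:1312.0393.

[LY] S. Lu, S.-T. Yau, *Holomorphic curves in surfaces of general type*, Proc. Natl. Acad. Sci. USA 87 (1990).

[McQ] M. McQuillan, *Diophantine approximations and foliations*, Publ. Math. IHÉS 87 (1998).

[Mi] Y. Miyaoka, *Algebraic surfaces with positive indices*, in: Classification of Algebraic and Analytic Manifolds, Progr. Math. 39 (1983).

[Mü1] N. Müller, *Inequalities of Miyaoka–Yau type & uniformisation of varieties of intermediate Kodaira dimension*, arXiv:2601.15138.

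[Mü2] N. Müller, *Characterising ball quotients through their (higher) Chern numbers*, arXiv:2602.05509.

[Mum] D. Mumford, *Hirzebruch's proportionality theorem in the non-compact case*, Invent. Math. 42 (1977).

[Na] A. Nadel, *The nonexistence of certain level structures on abelian varieties over complex function fields*, Ann. of Math. 129 (1989).

[OV] A. Ogus, V. Vologodsky, *Nonabelian Hodge theory in characteristic $p$*, Publ. Math. IHÉS 106 (2007).

[RT] E. Rousseau, B. Taji, *Orbifold Chern classes inequalities and applications*, arXiv:1611.06420.

[RU] X. Roulleau, G. Urzúa, *Chern slopes of simply connected complex surfaces of general type are dense in $[2,3]$*, Ann. of Math. 182 (2015).

[Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[Y] S.-T. Yau, *Calabi's conjecture and some new results in algebraic geometry*, Proc. Natl. Acad. Sci. USA 74 (1977).
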